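\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Cov}{\mathrm{Cov}}

\begin{document}

\title{Anderson localization under mixing conditions, and for the doubling map and the cat map at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a one-dimensional Schr\"odinger operator with a bounded and exponentially mixing potential has almost surely no continuous spectrum where the Lyapunov exponent is positive. No large deviation estimate or Wegner estimate is needed. Anderson localization follows, at every nonzero coupling, for all nonconstant H\"older potentials generated by the doubling map or the cat map. Bourgain and Schlag (2000) had treated these models at small coupling. We also obtain localization for every bounded nonconstant absolutely regular potential with $\sum_k\beta(2^k)<\infty$.
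\end{abstract}

\section{Introduction}

We address two questions on Schr\"odinger operators with weakly dependent potentials. The first is whether a positive Lyapunov exponent forces localization. The second is how often this exponent can vanish.

Let $V=(V_n)_{n\in\Z}$ be a stationary ergodic real sequence with $|V_n|\le M$. Let $\Lambda$ be $\Z$ or $\N=\{0,1,\dots\}$, and define on $\ell^2(\Lambda)$
\[
(H\psi)(n)=\psi(n+1)+\psi(n-1)+V_n\psi(n),
\]
where $\psi=0$ outside $\Lambda$. For a solution of $u_{n+1}+u_{n-1}+V_nu_n=Eu_n$, put $U_n=(u_n,u_{n-1})^T$. The transfer matrices $A(y,x)=A(y,x;E)\in SL_2(\R)$ are defined by $U_y=A(y,x)U_x$, and the Lyapunov exponent is
\[
L(E)=\lim_{n\to\infty}n^{-1}\,\Ex\log\|A(n,0;E)\| .
\]

For independent variables, $H$ has almost surely a basis of exponentially decaying eigenfunctions. This is due to Kunz and Souillard (1980) for laws with a bounded density, and to Carmona, Klein and Martinelli (1987) for singular laws. For dependent variables much less is known. Spectral averaging (Simon and Wolff, 1986) requires conditional densities, which the basic examples
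\begin{equation}\label{models}
V_n=\lambda f(2^nx \bmod 1)\qquad\text{and}\qquad V_n=\lambda f(T^nx),\quad
T=\begin{pmatrix}2&1\\1&1\end{pmatrix}\text{ on }\R^2/\Z^2,
\end{equation}
do not have. For small $\lambda$, Chulaevsky and Spencer (1995) computed the asymptotics of $L$ in such models. Bourgain and Schlag (2000) then proved localization for small $\lambda$, away from the center and the edges of the band. For the doubling map and any $\lambda\neq0$, Damanik and Killip (2005) excluded absolutely continuous spectrum. Avila, Damanik and Zhang (2023) proved that $L$ vanishes at most on a discrete set whenever $\lambda f$ is H\"older and nonconstant. In a second paper (2024) they obtained localization for sampling functions on subshifts that are locally constant or have small supremum norm. Damanik, Gorodetski and Kleptsyn (2025) treated block factors of independent sequences.

These proofs of localization pass through large deviation estimates for $\log\|A(n,0)\|$. We know of no such estimate for (\ref{models}) with general $f$ and $\lambda$, and to our knowledge localization in this generality has remained open. We prove it here.

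The method resembles the factorization lemma of Merlev\`ede, Peligrad and Rio (2009). To obtain a Bernstein inequality, they separate blocks by gaps proportional to their lengths, as in a Cantor set. Geometric mixing across such a gap pays for a factor that is exponentially large in the block length, and the errors are summed by a recurrence over geometric scales. Our blocks are spaced like those along a single branch of this construction. The analogue of their Laplace transform is the spectral measure of $H$, cut into exponentially many small energy intervals. It turns out that a spectrally typical energy is almost independent of a distant block. The only further input is Oseledets' theorem at each fixed energy.

\section{Results}

We use either of two dependence conditions. For a function $F$ on $[-M,M]^{2m+1}$, let $\|F\|$ be the sum of its supremum norm and its Lipschitz constant for the $\ell^\infty$ distance. The first condition is that, for some positive $c$ and $C_0$,
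\begin{equation}\label{cov}
\bigl|\Cov\bigl(F(V_{-m},\dots,V_m),G(V_{x-m},\dots,V_{x+m})\bigr)\bigr|\le \|F\|\,\|G\|\,e^{C_0m-c|x|}
\end{equation}
for all $m\ge1$, $x\in\Z$ and all $F,G$. Next, let $\beta(n)\in[0,1]$ be the total variation distance between the joint law of $(V_k)_{k\le0}$ and $(V_k)_{k\ge n}$ and the product of their laws. The sequence is absolutely regular if $\beta(n)\to0$. The second condition is
\begin{equation}\label{beta}
\sum\nolimits_{k\ge0}\beta(2^k)<\infty .
\end{equation}

\begin{definition}
We say that $H$ is localized on a Borel set $I$ if its continuous spectral part gives no mass to $I$, and every eigenfunction with eigenvalue $E\in I$ satisfies
\[
\lim_{|y|\to\infty,\ y\in\Lambda}|y|^{-1}\log|U_y|=-L(E)<0 .
\]
Anderson localization means that $H$ is localized on $\R$.
\end{definition}

All our results hold both for $\Lambda=\Z$ and for $\Lambda=\N$.

\begin{theorem}\label{main}
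Assume (\ref{cov}) or (\ref{beta}). Then, almost surely, $H$ is localized on $\{E:L(E)>0\}$. If in addition $\{E:L(E)=0\}$ is countable, Anderson localization holds almost surely.
\end{theorem}

Together with the positivity theorem of Avila, Damanik and Zhang (2023), this settles the problem for hyperbolic dynamics.

\begin{corollary}\label{hyp}
Let $(\Omega,T)$ be a topologically mixing subshift of finite type with a fixed point, and let $\Pb$ be the equilibrium state of a H\"older function. If $f$ is H\"older and nonconstant and $V_n=f(T^n\omega)$, then Anderson localization holds almost surely.

In particular it holds for Lebesgue almost every $x$ in both models (\ref{models}), the first on $\ell^2(\N)$, for every nonconstant H\"older $f$ and every $\lambda\ne0$.
\end{corollary}

For absolutely regular sequences we can control the zeros of $L$ directly.

\begin{theorem}\label{zeros}
If $V$ is absolutely regular and $V_0$ is not almost surely constant, then $\{E\in\R:L(E)=0\}$ is finite.
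\end{theorem}

Theorems \ref{main} and \ref{zeros} immediately give the following.

\begin{corollary}\label{betacor}
Anderson localization holds almost surely for every bounded nonconstant stationary potential satisfying (\ref{beta}).
\end{corollary}

\section{Discussion and Examples}

\textbf{1.} Let $T$ be a Lipschitz map of a bounded metric space, preserving a probability measure for which $\theta$-H\"older functions have exponentially decaying correlations. Let $V_n=f\circ T^n$ with $f$ $\theta$-H\"older. If $T$ is not invertible, take the two-sided stationary extension of this sequence. The function $F(f,f\circ T,\dots,f\circ T^{2m})$ has $\theta$-H\"older norm at most $\|F\|e^{Cm}$, so (\ref{cov}) holds by stationarity. Thus Theorem \ref{main} applies to every such system, whether or not it is uniformly hyperbolic.

\medskip
\textbf{2.} Condition (\ref{cov}) also holds when Rosenblatt's coefficients $\alpha(n)$ decrease geometrically, since the covariance is at most $4\alpha(|x|-2m)\|F\|\|G\|$ for $|x|>2m$. If such a potential is nonconstant, $\{L=0\}$ has Lebesgue measure zero by Kotani theory (Simon, 1983). Without absolute regularity we do not know whether this set can carry spectrum.

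\medskip
\textbf{3.} Corollary \ref{betacor} requires no regularity of the distributions. It covers all bounded nonconstant $m$-dependent stationary sequences, block factors among them. It also covers bounded nonconstant measurable functions of stationary Markov chains that converge in total variation at a polynomial rate, on average over the starting point.

\medskip
\textbf{4.} Deducing decay from a chain of good blocks is standard in multiscale analysis (von Dreifus and Klein, 1989), as is the use of independence between distant boxes; see also Jitomirskaya and Zhu (2019). In those arguments one sums the probability that a block is bad over all eigenvalues of a box, so this probability must beat a power of the scale. Here each energy is weighted by its spectral mass at the origin, and the total weight is at most $2$. Summability along dyadic scales is then enough, and Lemma \ref{summable} shows that it is automatic. The argument gives no rates, and we make no claim about dynamical localization.

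\section{Proofs}

We first fix some notation. Let $J=[-M-2,M+2]$, which contains the spectrum, and let $D=\log(4M+8)\ge2$. Fix an integer $K\ge4$. Under (\ref{cov}) we also require
\begin{equation}\label{K}
cK\ge 2(C_0+9D+1).
\end{equation}
Put $g(t)=\min(1,\max(0,1-t))$. For $m\ge1$ and $x\in\Z$, define
\[
h_m(x,E)=\min_{|v|=1}\bigl(|A(x+m,x;E)v|^2+|A(x-m,x;E)v|^2\bigr)^{1/2}.
\]
This is a function of $E$ and of $(V_{x-m},\dots,V_{x+m})$. For $|E|\le M+3$ the one-step matrices and their inverses have norm at most $2M+4$. By telescoping, $h_m$ is there $e^{Dm}$-Lipschitz in $E$ and in the potential. Given $\gamma>0$, set
\[
B_m(x)=\{E\in J:h_m(x,E)<e^{\gamma m}\},\qquad p_m(E)=\Pb\bigl(h_m(0,E)\le4e^{\gamma m}\bigr).
\]
We regard $B_m(x)$ as the set of energies for which the block around $x$ is bad.

Let $(\delta_x)$ be the canonical basis, with $\delta_x=0$ for $x\notin\Lambda$. Define the random measures
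\[
\mu_x(S)=\|\mathbf 1_S(H)\delta_x\|^2,\qquad \sigma_x=\mu_x+\mu_{x-1},\qquad\sigma=\sigma_0,
\]
and let $\nu=\Ex\sigma$. Each $\sigma_x$ has mass at most $2$. Since $\{\delta_0,\delta_{-1}\}$ is cyclic, $\sigma$ dominates all spectral measures of $H$.

\subsection{Preliminary lemmas}

The first two lemmas are deterministic. We begin with a form of the usual eigenfunction expansion.

\begin{lemma}\label{expansion}
For $\sigma$-almost every $E$ there are two real solutions $U,U'$, not both zero and satisfying $u_{-1}=u'_{-1}=0$ if $\Lambda=\N$, such that for every $x\in\Lambda$ the function
$\rho_x(E)=|U_x|^2+|U'_x|^2$
is a density of $\sigma_x$ with respect to $\sigma$. If $x\pm m\in\Lambda$ and $E\in J\setminus B_m(x)$, then
\begin{equation}\label{sub}
\rho_x(E)\le e^{-2\gamma m}\bigl(\rho_{x-m}(E)+\rho_{x+m}(E)\bigr).
\end{equation}
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{expansion}.} The matrix measure $(\langle\delta_a,\mathbf 1_S(H)\delta_b\rangle)_{a,b\in\{0,-1\}}$ has a density $Q(E)$ with respect to $\sigma$. It is real, nonnegative definite and of trace one, and it equals $\mathrm{diag}(1,0)$ if $\Lambda=\N$. For $n\in\Lambda$ we have $\delta_{n+1}+\delta_{n-1}+V_n\delta_n=H\delta_n$. Hence $(\delta_x,\delta_{x-1})^T=A(x,0;H)(\delta_0,\delta_{-1})^T$, and $\sigma_x$ has density $\mathrm{tr}(A(x,0)QA(x,0)^T)$. It remains to write $Q=U_0U_0^T+U_0'U_0'^T$. Inequality (\ref{sub}) follows from the definition of $h_m$, applied to $U$ and to $U'$. $\diamond$

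\medskip
We now introduce a substitute for the mass of a short energy interval that depends on finitely many variables. For an integer $R\ge1$ and $0<\eta<1$, let
\[
w_{R,\eta}(E)=\sum_{a\in\{0,-1\}}\ \sup_{\psi}\frac{|\psi(a)|^2}{\|\psi\|^2+\eta^{-2}\|(H-E)\psi\|^2},
\]
where $\psi\neq0$ is supported in $\Lambda\cap[-R,R]$. Call a Borel set $S$ \emph{$(R,\eta)$-confined} if
\[
\sigma\bigl(S\cap[E,E+\eta)\bigr)\le5\,w_{R,\eta}(E)\quad\text{for every }E\in\R .
\]
A Borel subset of a confined set is confined.

\begin{lemma}\label{local}
(a) $w_{R,\eta}(E)$ is a function of $(V_{-R},\dots,V_R)$ with $\|w_{R,\eta}(E)\|\le6/\eta$, and
\begin{equation}\label{poisson}
w_{R,\eta}(E)\le\int\frac{\sigma(dE')}{1+\eta^{-2}(E'-E)^2}.
\end{equation}
(b) A Borel set $S$ is $(R,\eta)$-confined if $\sigma_R(S)+\sigma_{-R}(S)\le\eta^2$, and also if $R\ge2\eta^{-2}$.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{local}.} (a) The vector $H\psi$ involves $V$ only on the support of $\psi$. For $\|\psi\|=1$, the square root of the denominator is at least $1$ and is $\eta^{-1}$-Lipschitz in $V$. So each supremum is at most $1$ and is $2\eta^{-1}$-Lipschitz. With $W=1+\eta^{-2}(H-E)^2$, the Cauchy--Schwarz inequality gives $|\psi(a)|^2\le\langle\delta_a,W^{-1}\delta_a\rangle\langle\psi,W\psi\rangle$, which yields (\ref{poisson}).

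(b) We may assume $S\subset[E,E+\eta)$. Fix $a\in\{0,-1\}$ with $\mu_a(S)>0$ and put $\varphi=\mathbf 1_S(H)\delta_a$. Then
\[
\varphi(a)=\|\varphi\|^2=\mu_a(S),\qquad\|(H-E)\varphi\|\le\eta\|\varphi\|,\qquad|\varphi(y)|^2\le\mu_y(S)\|\varphi\|^2 .
\]
For $1\le r\le R$, let $\psi$ be the restriction of $\varphi$ to $[-r,r-1]$. Computing the boundary terms, we get $\|(H-E)\psi\|\le\eta\|\varphi\|+t_r$, where
\[
t_r^2=|\varphi(r)|^2+|\varphi(r-1)|^2+|\varphi(-r)|^2+|\varphi(-r-1)|^2 .
\]
Under the first hypothesis, $t_R\le\eta\|\varphi\|$. Under the second, $t_r\le\eta\|\varphi\|$ for some $r\le R$, because $\sum_rt_r^2\le2\|\varphi\|^2$. For this $r$, the ratio in the definition of $w_{R,\eta}$ is at least $\mu_a(S)/5$. We conclude by summing over $a$. $\diamond$

\medskip
From here to the end of Section \ref{secmain} we assume (\ref{cov}) or (\ref{beta}). The next lemma replaces a large deviation estimate. Its proof is a converse Borel--Cantelli argument.

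\begin{lemma}\label{summable}
If $E\in J$ and $L(E)>\gamma$, then $\sum_{k\ge0}p_{2^k}(E)<\infty$.
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{summable}.} Let $U^u,U^s$ be the solutions of Lemma \ref{osel}(a) in the Appendix. Let $U=aU^u+bU^s$ be any solution with $|U_x|=1$. Since Wronskians are constant, $|a|\le|U_{x+m}||U^s_{x+m}|$ and $|b|\le|U_{x-m}||U^u_{x-m}|$. From $1\le|a||U^u_x|+|b||U^s_x|$ we obtain
\[
1\le h_m(x,E)\bigl(|U^s_{x+m}||U^u_x|+|U^u_{x-m}||U^s_x|\bigr).
\]
Thus, almost surely, $h_m(Km,E)\ge e^{L(E)m-o(m)}$. Put
\[
Y_k=g\bigl(h_{2^k}(K2^k,E)-4e^{\gamma2^k}\bigr)\in[0,1].
\]
Then $\sum_kY_k<\infty$ almost surely, and $\Ex Y_k\ge p_{2^k}(E)$ by stationarity. It suffices to show that $\sum_k\Ex Y_k<\infty$.

Assume (\ref{cov}), and let $k<l$ and $m=2^l$. The variables $Y_k$ and $Y_l$ are functions of norm at most $2e^{Dm}$ of two windows of radius $m$, whose centers are at least $Km/2$ apart. By (\ref{K}), $|\Cov(Y_k,Y_l)|\le4e^{-m}$. Hence $\mathrm{Var}(\sum_{k\le n}Y_k)\le\sum_{k\le n}\Ex Y_k+O(1)$. If $\sum_k\Ex Y_k$ were infinite, Chebyshev's inequality would give $\sum_kY_k=\infty$ almost surely, a contradiction.

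Assume now (\ref{beta}). The windows of $Y_k$ and $Y_{k+1}$ are at distance $(K-3)2^k\ge2^k$. By Lemma \ref{berbee} and the Borel--Cantelli lemma, there are independent variables $Y_k^*$, distributed as $Y_k$, with $Y_k^*=Y_k$ for all large $k$. So $\sum_kY_k^*<\infty$ almost surely. For independent variables in $[0,1]$ this forces $\sum_k\Ex Y_k^*<\infty$. $\diamond$

\medskip
We come to the factorization lemma. A random set will mean a set whose indicator is jointly measurable in $(V,E)$. Put
\[
\eta_m=e^{-4Dm}.
\]

\begin{lemma}\label{factor}
Let $\cE\subset J$ be a nonempty compact set on which $\sum_kp_{2^k}$ is bounded. There are numbers $\varepsilon_m$ with $\sum_k\varepsilon_{2^k}<\infty$ and the following property. If $R\ge m$, $|x|\ge KR$, and $S\subset\cE$ is a random set that is almost surely $(R,\eta_m)$-confined, then
\[
\Ex\,\sigma\bigl(S\cap B_m(x)\bigr)\le\varepsilon_m .
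\]
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{factor}.} Write $\eta=\eta_m$. The letter $C$ denotes constants depending only on $M$.

\medskip\noindent\textbf{Step 1. Discretization.} Let $I$ be the set of integers $i$ such that $[i\eta,(i+1)\eta)$ meets $\cE$. It has at most $C/\eta$ elements. For $i\in I$ put
\[
w_i=w_{R,\eta}(i\eta),\qquad Y_i=g\bigl(h_m(x,i\eta)-2e^{\gamma m}\bigr).
\]
If $[i\eta,(i+1)\eta)$ meets $B_m(x)$, then $h_m(x,i\eta)\le e^{\gamma m}+e^{Dm}\eta\le2e^{\gamma m}$, so $Y_i=1$. Since $S$ is confined,
\begin{equation}\label{disc}
\sigma\bigl(S\cap B_m(x)\bigr)\le5\sum\nolimits_{i\in I}w_iY_i .
\end{equation}

\noindent\textbf{Step 2. Factorization across the gap.} Under (\ref{cov}), applied to windows of radius $R$, Lemma \ref{local}(a) and (\ref{K}) give
\[
\sum_{i\in I}|\Cov(w_i,Y_i)|\le C\eta^{-2}e^{Dm}e^{(C_0-cK)R}\le Ce^{(9D+C_0-cK)R}\le Ce^{-m}.
\]
To treat (\ref{beta}), note that
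\begin{equation}\label{five}
\sum\nolimits_{i\in\Z}\bigl(1+(t-i)^2\bigr)^{-1}\le5\qquad(t\in\R).
\end{equation}
By (\ref{poisson}), $\sum_iw_iY_i$ is therefore a function with values in $[0,10]$ of two groups of variables at distance at least $m$. So $|\sum_i\Cov(w_i,Y_i)|\le10\beta(m)$. In both cases
\begin{equation}\label{fact}
\sum\nolimits_{i\in I}\Ex(w_iY_i)\le\sum\nolimits_{i\in I}\Ex w_i\,\Ex Y_i+\kappa_m,\qquad\text{with }\sum\nolimits_k\kappa_{2^k}<\infty .
\end{equation}

\noindent\textbf{Step 3. The product term.} By (\ref{poisson}),
\[
\sum_{i\in I}\Ex w_i\,\Ex Y_i\le\int\sum_{i\in I}\frac{\Ex Y_i}{1+(E/\eta-i)^2}\,\nu(dE).
\]
The indices with $|E-i\eta|>\sqrt\eta$ contribute at most $4\sqrt\eta$ to the integrand. Let $\pi(E)$ be the point of $\cE$ nearest to $E$, the smaller one in case of a tie. If $i\in I$ and $|E-i\eta|\le\sqrt\eta$, then $|\pi(E)-i\eta|\le3\sqrt\eta\le e^{-Dm}$. For such $i$, the inequality $Y_i>0$ implies $h_m(x,\pi(E))\le2e^{\gamma m}+2\le4e^{\gamma m}$, whence $\Ex Y_i\le p_m(\pi(E))$. By (\ref{disc}), (\ref{five}) and (\ref{fact}), we may take
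\[
\varepsilon_m=25\int p_m(\pi(E))\,\nu(dE)+40\sqrt{\eta_m}+5\kappa_m .
\]
Neither $\nu$ nor $\pi$ depends on $m$, so the hypothesis on $\cE$ gives $\sum_k\varepsilon_{2^k}<\infty$. $\diamond$

\subsection{Proof of Theorem \ref{main}.}\label{secmain}

In the first two steps, $\gamma>0$ and a set $\cE$ as in Lemma \ref{factor} are fixed. If $\Lambda=\N$, negative positions are to be ignored.

\medskip\noindent\textbf{Step 1. The recurrence.} Choose a power of two $N\ge2K$ and an integer $n\ge N$ with $\gamma n\ge8DN+2$. Let $m_0$ be any power of two with $e^{\gamma m_0}\ge2$, and set
\[
m_j=N^jm_0,\qquad R_0=\lceil2\eta_{m_0}^{-2}\rceil,\qquad R_{j+1}=KR_j+nm_j .
\]
Then $R_j\ge m_j$. Moreover $R_{j+1}/m_{j+1}\le R_j/(2m_j)+n/N$, so there is an integer $B$, depending on $m_0$, with
\begin{equation}\label{ratio}
R_j\le Bm_j\quad\text{for all }j .
\end{equation}
Define random sets by $S_0=\cE$ and
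\[
S_{j+1}=S_j\setminus\bigcup_{|i|<n}\bigl(B_{m_j}(R_{j+1}+im_j)\cup B_{m_j}(-R_{j+1}+im_j)\bigr).
\]
We claim that $S_j$ is $(R_j,\eta_{m_j})$-confined. For $j=0$ this is the second case of Lemma \ref{local}(b). Next, integrate (\ref{sub}) over $S_{j+1}$. For $x=\pm R_{j+1}+im_j$ with $|i|<n$, we obtain
\[
\sigma_x(S_{j+1})\le e^{-\gamma m_j}\max\bigl(\sigma_{x-m_j}(S_{j+1}),\sigma_{x+m_j}(S_{j+1})\bigr).
\]
After $n$ iterations,
\[
\sigma_{R_{j+1}}(S_{j+1})+\sigma_{-R_{j+1}}(S_{j+1})\le4e^{-\gamma nm_j}\le\eta_{m_{j+1}}^2 .
\]
The claim follows from the first case of Lemma \ref{local}(b).

All the centers $x$ used to define $S_{j+1}$ satisfy $|x|\ge KR_j$. So Lemma \ref{factor} gives $\Ex\sigma(S_j\setminus S_{j+1})\le4n\varepsilon_{m_j}$. With $S_\infty=\bigcap_jS_j$, we conclude that
\begin{equation}\label{loss}
\Ex\,\sigma(\cE\setminus S_\infty)\le4n\sum\nolimits_{k:\,2^k\ge m_0}\varepsilon_{2^k}.
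\end{equation}

\noindent\textbf{Step 2. Decay on $\cE$.} For any integer $B'$, Lemma \ref{factor} and (\ref{ratio}) give
\[
\sum_j\ \sum_{KB\le|i|\le B'}\Ex\,\sigma\bigl(S_\infty\cap B_{m_j}(im_j)\bigr)\le2B'\sum_j\varepsilon_{m_j}<\infty .
\]
Also $\int\sum_x(1+x^2)^{-1}\rho_x\,d\sigma<\infty$. Hence, almost surely, $\sigma$-almost every $E\in S_\infty$ has two properties:
\begin{itemize}
\item[(i)] for each $B'$ and all large $j$, $E\notin B_{m_j}(im_j)$ whenever $KB\le|i|\le B'$;
\item[(ii)] $\rho_x(E)\le C_E(1+x^2)$ for all $x\in\Lambda$, with $C_E<\infty$.
\end{itemize}
Fix such an $E$ and an integer $\ell>KB+1$, and take $B'=2\ell N$. For $|y|$ large, choose $j$ with $\ell m_j\le|y|<\ell Nm_j$. Let $i$ be $y/m_j$ rounded toward zero. By (i), we can iterate (\ref{sub}) $|i|-KB$ times starting from $im_j$, and all points reached have modulus at most $2|y|$. Using (ii) and $\rho_y\le e^{2Dm_j}\rho_{im_j}$, we get
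\[
\rho_y(E)\le e^{2Dm_j}\bigl(2e^{-2\gamma m_j}\bigr)^{|i|-KB}C_E(1+4y^2).
\]
Here $|i|\le\ell N$, $m_j\le|y|/\ell$ and $(|i|-KB)m_j\ge|y|(1-(KB+1)/\ell)$. Letting $|y|\to\infty$ and then $\ell\to\infty$ yields
\begin{equation}\label{decay}
\limsup_{|y|\to\infty}|y|^{-1}\log\rho_y(E)\le-2\gamma .
\end{equation}
Since $n$ does not depend on $m_0$, the right side of (\ref{loss}) tends to zero as $m_0\to\infty$. Therefore, almost surely, (\ref{decay}) holds for $\sigma$-almost every $E\in\cE$.

\medskip\noindent\textbf{Step 3. Localization on $\{L>0\}$.} By Lemma \ref{summable} and the inner regularity of $\nu$, countably many sets $\cE$ as above cover $J\cap\{L>\gamma\}$ up to a $\nu$-null set. Such a set is almost surely $\sigma$-null. Let $\gamma$ range over the positive rationals. We find that, almost surely, for $\sigma$-almost every $E$ with $L(E)>0$, the upper limit in (\ref{decay}) is at most $-2L(E)$.

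By Lemma \ref{expansion}, each such $E$ is an eigenvalue, with an eigenfunction satisfying $\limsup|y|^{-1}\log|U_y|\le-L(E)$. There are only countably many eigenvalues, so $\sigma$ is purely atomic on $\{L>0\}$. Conversely, each eigenvalue is simple and is an atom of $\sigma$, so this bound applies to every eigenfunction with $L(E)>0$. The matching lower bound follows from $|U_y|\ge|U_0|/\|A(y,0)\|$ and Lemma \ref{osel}(b).

\medskip\noindent\textbf{Step 4. Zeros of $L$.} Suppose $\{L=0\}$ is countable. It then carries no continuous measure, and it remains to show that a fixed $E$ with $L(E)=0$ is almost surely not an eigenvalue. The event that some nonzero solution has $U_n\to0$ as $n\to+\infty$ is shift invariant. Suppose it has probability one. The solution is unique up to a scalar, so $\log(|U_n|/|U_{n+1}|)$ is a stationary sequence whose partial sums tend to $+\infty$. By Lemma \ref{kesten}, $|U_n|$ decays exponentially. This gives $L(E)>0$, a contradiction. By ergodicity the event has probability zero. $\diamond$

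\subsection{Proof of Corollary \ref{hyp}.}

Equilibrium states of H\"older functions on a mixing subshift have exponential decay of correlations (Bowen, 1975). So (\ref{cov}) holds by the first comment of Section 3. By Lemma \ref{adz}, $\{L=0\}$ is discrete, hence countable, and Theorem \ref{main} applies.

The doubling map is a H\"older factor of the full shift on two symbols. The cat map is a H\"older factor of the edge shift whose adjacency matrix is the matrix in (\ref{models}) (Adler and Weiss, 1970). Both shifts are mixing and have a fixed point. In both cases Lebesgue measure is the image of the measure of maximal entropy. This gives the second assertion. $\diamond$

\subsection{Proof of Theorem \ref{zeros}.}

Suppose that $L$ vanishes on a countably infinite set $Z$. We shall show that $V_0$ is a function of $(V_n)_{n<0}$. By stationarity it is then a function of $(V_n)_{n\le-k}$ for every $k$, and $\beta(k)\to0$ makes it constant.

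Let $\mathcal P$ be the compact space of probability measures on the real projective line. We now regard $E$ as an indeterminate. The group $SL_2(\R[E])$ contains the transfer matrices and acts on $\mathcal P^Z$ by evaluation at the points of $Z$. Lemma \ref{ledr} provides a stationary sequence $\xi_n\in\mathcal P^Z$ with $\xi_n=A(n,0)\xi_0$, such that $\xi_n$ is almost surely a function of $(V_k)_{k<n}$ and also a function of $(V_k)_{k\ge n}$. Let $\Gamma$ be the stabilizer of $\xi_0$ in $SL_2(\R[E])$.

\medskip\noindent\textbf{Step 1. Elements of $\Gamma$.} Choose $r$ with $\beta(r)<1$. Let $\mathcal R$ be the closed set of pairs $(\xi,P\xi)$, where $P$ is a product of $r$ one-step matrices with potential values in $[-M,M]$. The pair $(\xi_0,\xi_r)$ lies in $\mathcal R$ almost surely, and its law is within $\beta(r)$ of the product of its marginals. So $\mathcal R$ has positive product measure, and there is $\xi^*$ with $\Pb((\xi^*,\xi_0)\in\mathcal R)>0$.

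By ergodicity, almost surely $(\xi^*,\xi_n)\in\mathcal R$ for infinitely many $n$ of each sign. For these $n$ write $\xi_n=P_n\xi^*$, where $P_n$ has degree at most $r$, and fix one of them, $n_0$. Then
\begin{equation}\label{elements}
A(0,n_0)P_{n_0}P_n^{-1}A(n,0)\in\Gamma ,
\end{equation}
and the degree of the factor in front of $A(n,0)$ is bounded in $n$.

\medskip\noindent\textbf{Step 2. A quadratic form attached to $\Gamma$.} The stabilizer in $SL_2(\R)$ of an element of $\mathcal P$ is compact or preserves a set of one or two lines (Furstenberg, 1963). In each case its commutator subgroup is abelian. Since $Z$ is infinite, $\Gamma$ embeds in a product of such groups and is solvable. By the Lie--Kolchin theorem, a subgroup $\Gamma'$ of finite index has a common left eigenvector $\phi$ over the algebraic closure of $\R(E)$. We view $\phi$ as a linear form.

Embed this field in an algebraic closure $\mathbb K$ of the field of Laurent series $\R((1/E))$, and extend to $\mathbb K$ the absolute value $|\cdot|=e^{\deg}$. We claim that there is a nonzero quadratic form $q$ on $\mathbb K^2$ with
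\begin{equation}\label{form}
|q(Pv)|=|q(v)|\qquad(P\in\Gamma',\ v\in\mathbb K^2).
\end{equation}
Suppose first that $\phi$ is proportional to a form over $\R(E)$. The corresponding eigenvalue of $P$ and its inverse are then rational functions and are roots of $X^2-(\mathrm{tr}P)X+1$. Both are therefore polynomials, hence constants, and $q=\phi^2$ works. Otherwise $\phi$ has a Galois conjugate $\phi'$ that is not proportional to it. This is another common eigenvector. The two eigenvalues of $P$ have product $1$, and $q=\phi\phi'$ works.

\medskip\noindent\textbf{Step 3. The past determines $V_0$.} The continued fractions
\[
s_+=\cfrac{1}{E-V_0-\cfrac{1}{E-V_1-\cdots}},\qquad s_-=\cfrac{1}{E-V_{-1}-\cfrac{1}{E-V_{-2}-\cdots}}
\]
converge in $\R((1/E))$. We have $s_+=E^{-1}+V_0E^{-2}+\cdots$ and $|s_-|=e^{-1}$, so the vectors $v_+=(s_+,1)^T$ and $v_-=(1,s_-)^T$ are not proportional. By the recursion defining the transfer matrices, $A(\pm n,0)v_\pm$ has maximum norm $e^{-n}$ for $n\ge0$.

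Multiply the matrices (\ref{elements}) on the left by members of a finite set of coset representatives, so that they lie in $\Gamma'$. We obtain elements of $\Gamma'$ that send $v_+$ arbitrarily close to $0$, and others that do the same to $v_-$. By (\ref{form}), $q(v_+)=q(v_-)=0$.

Now let $V'$ be a copy of $V$ with the same past $(V_n)_{n<0}$ and a conditionally independent future. Almost surely $V'$ has the same $\xi_0$, hence the same $\Gamma$, and we may use the same $q$. Thus $q(v_+')=0$ as well. A nonzero binary quadratic form vanishes on at most two lines, and neither $v_+$ nor $v'_+$ is proportional to $v_-$. So $s_+=s_+'$ and $V_0=V_0'$. By conditional independence, $V_0$ is almost surely a function of the past. $\diamond$

\section{Appendix}

We collect the known results used above. The sequence $V$ is bounded, stationary and ergodic. Part (a) of the first lemma is Oseledets' theorem (see Ruelle, 1979), and part (b) is due to Craig and Simon (1983).

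\begin{lemma}\label{osel}
(a) Fix $E$ with $L(E)>0$. Almost surely there are solutions $U^u,U^s$ with $\det(U_n^u,U_n^s)=1$ such that $n^{-1}\log|U^u_n|\to L(E)$ and $n^{-1}\log|U_n^s|\to-L(E)$ as $n\to+\infty$.

(b) Almost surely, $\limsup_{|n|\to\infty}|n|^{-1}\log\|A(n,0;E)\|\le L(E)$ for all $E$ simultaneously.
\end{lemma}

\begin{lemma}[Berbee (1979)]\label{berbee}
Let $Y_0,Y_1,\dots$ be real functions of successive blocks of $V$, where blocks $k$ and $k+1$ are at distance at least $d_k$. On an enlarged probability space there are independent variables $Y_k^*$, distributed as $Y_k$, with $\Pb(Y_{k+1}^*\ne Y_{k+1})\le\beta(d_k)$.
\end{lemma}

\begin{lemma}[Kesten (1975)]\label{kesten}
If the partial sums $S_n$ of a stationary real sequence tend to $+\infty$ almost surely, then $\liminf S_n/n>0$ almost surely.
\end{lemma}

In the next lemma, existence follows by compactness. The measurability assertion is Ledrappier's invariance principle, applied to the cocycle and to its inverse; see also Avila and Viana (2010).

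\begin{lemma}[Ledrappier (1986)]\label{ledr}
Let $E$ be real with $L(E)=0$, and let $\tau$ be the shift. There is a measurable map $V\mapsto\theta(V)\in\mathcal P$ with $\theta(\tau V)=A(1,0;E)\theta(V)$ almost surely. Any such map agrees almost surely with a function of $(V_n)_{n\ge0}$, and also with a function of $(V_n)_{n<0}$.
\end{lemma}

\begin{lemma}[Avila, Damanik and Zhang (2023)]\label{adz}
Let $(\Omega,T)$ be a subshift of finite type with a fixed point. Let $\Pb$ be a fully supported ergodic measure with local product structure, for instance the equilibrium state of a H\"older function on a mixing subshift. If $f$ is H\"older and nonconstant and $V_n=f\circ T^n$, then $\{E:L(E)=0\}$ is discrete.
\end{lemma}

\end{document}
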